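\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\let\ge=\geqslant
\let\le=\leqslant

\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\CE}{\overline{\mathbb C}}
\newcommand{\UD}{\mathbb D}
\newcommand{\clS}{\mathcal S}
\newcommand{\di}{\mathrm d}
\newcommand{\Phisc}{\Phi_{\mathrm{sc}}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\proofbox}{\hfill$\Box$\par\medskip}

\begin{document}

\title[Harmonic measure and holomorphic motions]{Harmonic measure of arbitrary plane domains,
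Littlewood's constants,\\ and holomorphic motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2003, Binder, Makarov and Smirnov [Duke Math. J. \textbf{117}] proved, for polynomial Julia
sets, the conjecture that the dimension spectrum of harmonic measure obeys the same universal bound
in arbitrary plane domains as in simply connected ones. We prove the conjecture in full. It follows
from an inequality for point charges, which we obtain by deforming their potential in a holomorphic
motion. The same inequality shows that the largest mean spherical derivative of a polynomial of
degree~$n$ agrees, up to a power of~$\log n$, with the largest length of a Green equipotential at
level~$1/n$ in a normalized simply connected domain.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
How strongly harmonic measure can concentrate is a central question of Geometric Function Theory,
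see, e.g.~\cite{GM,Mak}. Given a plane domain with harmonic measure~$\omega$, consider the boundary
points around which arbitrarily small disks of radius~$r$ carry measure about~$r^\alpha$ or more.
Let $\Phi(\alpha)$ be the supremum of the Hausdorff dimension of this set over all domains, and let
$\Phisc(\alpha)$ be the supremum over simply connected domains; see Sect.\,\ref{S_pre} for the
definitions. The function $\Phisc$ can be studied by means of the Riemann map. Makarov~\cite{Mak}
expressed it through the universal integral means spectrum~$B$ of bounded univalent functions. For
arbitrary domains this tool is missing. There the basic result is the theorem of Jones and
Wolff~\cite{JW} that $\omega$ lives on a set of dimension at most one.

It has long been conjectured that $\Phi(\alpha)=\Phisc(\alpha)$ for all $\alpha\ge1$. Binder, Makarov
and Smirnov~\cite{BMS} established the corresponding statement for domains bounded by polynomial
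Julia sets. A reduction of the general case to Julia sets was announced by Binder and Jones more
than twenty years ago, see~\cite{BS}; to our knowledge, no proof has appeared. In
Sect.\,\ref{S_dim} we prove the conjecture, see Theorem~\ref{TH_dim}, by an argument that involves
no iteration. Consequently, the known estimates of $\Phisc$, such as that of Jones and
Makarov~\cite{JM}, hold in every plane domain.

A related problem goes back to Littlewood~\cite{Lit}: how large can the integral of
$|P'|/(1+|P|^2)$ over the unit disk be for a polynomial~$P$ of degree~$n$? The Cauchy\,--\,Schwarz
inequality gives $O(n^{1/2})$. Lewis and Wu~\cite{LW} showed that the growth exponent is less
than~$1/2$, and Eremenko~\cite{Er} showed that it is positive. Relying on the announcement of Binder
and Jones, Beliaev and Smirnov~\cite{BS} identified the exponent with~$B(1)$.
Theorem~\ref{TH_Lit} in Sect.\,\ref{S_Lit} proves this unconditionally. It also goes beyond
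exponents: the two extremal quantities are compared for each~$n$, with only a logarithmic loss.

Our method resembles an idea of Gumenyuk and Prause~\cite{GP}. They let the Herglotz function of a
Loewner chain depend holomorphically on a parameter, which turns the chain into a holomorphic
motion; for Becker's extensions~\cite{Be} this multiplies the Beltrami coefficient by the
parameter. We do something similar with the level lines of a logarithmic potential. They play the role of a
chain with Herglotz function~$1$, although their topology changes, and we replace~$1$ by any~$s$
with $\Re s>0$. For Green functions of polynomial Julia sets this is the wringing deformation of
Branner and Hubbard~\cite{BH}, and its use together with the maximum principle is due
to~\cite{BMS}. What is new here is to apply it to point charges. Each charge is surrounded by a
level line of its own. The conformal radii of these lines have logarithms harmonic in~$s$, and as
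$\Re s\to0$ all the levels merge, leaving a simply connected problem. The outcome,
Theorem~\ref{TH_charges} in Sect.\,\ref{S_charges}, is valid for arbitrary measures.

Sect.\,\ref{S_pre} fixes the notation. The main results occupy
Sect.\,\ref{S_charges}\,--\,\ref{S_Lit}, and Sect.\,\ref{S_ex} discusses their hypotheses. An
auxiliary fact about integral means is postponed to Sect.\,\ref{S_unif}.

\section{Preliminaries}\label{S_pre}
We write $D(a,r)$ for an open disk, $\UD:=D(0,1)$, $\Delta:=\C\setminus\overline\UD$, and $\di A$ for
the area element. The letters $C$ and $c$ denote positive constants that may change from line to
line. They depend only on the exponents involved, unless stated otherwise. For $0<\eta\le1$ we put
$\ell(\eta):=\log(e/\eta)$.

\begin{definition}
Let $\Omega\subset\CE$ be a domain with non-polar complement and let $\omega$ be its harmonic measure
at some point. The \textsl{lower pointwise dimension} of~$\omega$ is
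$$
\alpha_\omega(z):=\liminf_{r\to0}\frac{\log\omega(D(z,r))}{\log r}.
$$
The \textsl{universal dimension spectrum} is
$\Phi(\alpha):=\sup_\Omega\dim\{z\colon\alpha_\omega(z)\le\alpha\}$, where $\dim$ is the Hausdorff
dimension. The supremum over simply connected domains is denoted by~$\Phisc(\alpha)$.
\end{definition}

\begin{definition}
For $0\le t\le2$, the \textsl{universal integral means spectrum} is
$$
B(t):=\sup_h\,\limsup_{r\to1^-}
\frac{\log\int_0^{2\pi}|h'(re^{i\theta})|^t\,\di\theta}{\log(1/(1-r))},
$$
where $h$ runs over the bounded univalent functions in~$\UD$. We put $\Pi(t):=B(t)+1-t$.
\end{definition}
Clearly $B\ge0$, and the functions $(1-z)^\varepsilon$ show that $\Pi\ge0$.

Let $\Sigma$ be the class of univalent functions $f(\zeta)=\zeta+b_0+b_1/\zeta+\ldots$ in~$\Delta$.
We use the following standard facts~\cite{Pom}. The set $E:=\C\setminus f(\Delta)$ has area at
most~$\pi$ and lies in $\overline{D(b_0,2)}$. Moreover, $|f(\zeta)-b_0|\le2|\zeta|$ in~$\Delta$, and
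$|f(\zeta)-\zeta-b_0|\le1$ for $|\zeta|\ge2$. The theorems of Koebe and Bieberbach, applied in
$D(\zeta,|\zeta|-1)$, give
\begin{equation}\label{EQ_Koebe}
(|\zeta|-1)|f'(\zeta)|\le4\dist(f(\zeta),E),\qquad
\Big|\frac{f''(\zeta)}{f'(\zeta)}\Big|\le\frac4{|\zeta|-1}.
\end{equation}

\begin{definition}
For $0<t\le2$, $y>0$ and $0<\eta\le1$, let
$$
M_t(y):=\sup_{f\in\Sigma}\int_0^{2\pi}|f'(e^{y+i\theta})|^t\,\di\theta,\qquad
L_t(\eta):=\sup_{\eta\le y\le1}y^{t-1}M_t(y).
$$
\end{definition}
By subharmonicity, each of these integrals is non-increasing in~$y$ and is at least~$2\pi$. In
particular, $L_1(\eta)=M_1(\eta)$. Up to the factor~$e^\eta$, this is the largest length of the
equipotential at level~$\eta$ for a continuum of capacity one. By Theorem~\ref{TH_unif} in
Sect.\,\ref{S_unif},
\begin{equation}\label{EQ_L}
\limsup_{\eta\to0}\frac{\log L_t(\eta)}{\log(1/\eta)}=\Pi(t).
\end{equation}

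We also need some potential theory~\cite{Ran}. For a compactly supported probability measure~$\nu$,
put $V^\nu(z):=\int\log|z-w|\,\di\nu(w)$. Let $\tau$ be the equilibrium measure of a compact set~$K$
of positive logarithmic capacity. Then $\tau$ does not charge polar sets, and by Frostman's theorem
\begin{equation}\label{EQ_Frostman}
V^\tau\ge\log\capa K\ \text{ in~$\C$, with equality quasi-everywhere on~$K$}.
\end{equation}
For any compact~$K$ and any $\gamma>0$,
\begin{equation}\label{EQ_content}
\area K\le\pi(\capa K)^2,\qquad \mathcal H^\gamma_\infty(K)\le C(\capa K)^\gamma,
\end{equation}
where $\mathcal H^\gamma_\infty$ is the Hausdorff content. The first inequality is P\'olya's. For the
second, Frostman's lemma gives a measure on~$K$ of mass $M\ge c\,\mathcal H^\gamma_\infty(K)$ that
assigns at most $r^\gamma$ to each disk of radius~$r$. After division by~$M$, its logarithmic energy
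is at most $\gamma^{-1}\log(e/M)$.

Finally, the quasiconformal automorphism of~$\CE$ that fixes $0$, $1$, $\infty$ and has Beltrami
coefficient~$\lambda\mu$, where $\|\mu\|_\infty\le1$, depends holomorphically on $\lambda\in\UD$ at
every point. This is the Ahlfors\,--\,Bers theorem, see~\cite[Chapter~5]{AIM}.

\section{Point charges and a holomorphic motion of level lines}\label{S_charges}
The next theorem limits the sizes of disks in each of which the field of a single charge dominates
the field of all the remaining mass.

\begin{theorem}\label{TH_charges}
Let $0<t\le2$ and $0<\eta\le1$, and let $\nu$ be a compactly supported probability measure in~$\C$.
Let $a_1,\ldots,a_N\in\overline\UD$ be distinct points with $m_j:=\nu(\{a_j\})\ge\eta$. Suppose that
$\delta_j\in(0,1]$ are such that $\nu\big(D(a_j,\delta_j)\setminus\{a_j\}\big)=0$ and
\begin{equation}\label{EQ_field}
\bigg|\int_{\C\setminus\{a_j\}}\frac{\di\nu(w)}{z-w}\bigg|\le\frac{m_j}{\delta_j}
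\qquad\text{for all $z\in D(a_j,\delta_j)$}.
\end{equation}
Then, with $C$ depending only on~$t$,
$$
\sum_{j=1}^N\delta_j^{\,t}\le C\,\ell(\eta)^{t+1}L_t(\eta).
$$
\end{theorem}

The deformation will reduce the theorem to the following statement about simply connected domains.

\begin{lemma}\label{LM_sc}
Let $f\in\Sigma$ and $E:=\C\setminus f(\Delta)$. Let $a_j\in E$ and $r_j\in(0,1]$, $j=1,\ldots,N$, be
such that the disks $D(a_j,r_j/4)$ are pairwise disjoint. Suppose that each disk $D(a_j,9r_j)$
contains a point $z_j\in f(\Delta)$ with $\log|f^{-1}(z_j)|\ge\eta$. Then
$\sum_jr_j^t\le C\ell(\eta)^{t+1}L_t(\eta)$.
\end{lemma}
\begin{proof}
Put $w(\zeta):=(|\zeta|-1)|f'(\zeta)|$ and write $z_j=f(e^{y_j+i\theta_j})$. Follow the curve
$y\mapsto f(e^{y+i\theta_j})$, $y\ge y_j$, until its distance from $z_j$ first equals~$r_j$. This arc
lies in $D(a_j,10r_j)$, so $\eta\le y\le3$ on it. Its length is at least~$r_j$ and at most
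$C\max w\int_\eta^3\di y/y$, the maximum being taken along the arc. Together with~\eqref{EQ_Koebe},
this gives a point $\zeta_j$ such that
\begin{equation}\label{EQ_zeta}
\eta\le\log|\zeta_j|\le3,\qquad|f(\zeta_j)-a_j|\le10r_j,\qquad
\frac{c\,r_j}{\ell(\eta)}\le w(\zeta_j)\le40r_j.
\end{equation}

For $k\ge0$ and $y=2^{2-k}$, divide the annulus $y/2<\log|\zeta|\le y$ by rays into $2^k$ equal
boxes~$R$, and let $w_R:=\sup_Rw$. By~\eqref{EQ_Koebe}, $w\ge cw_R$ on~$R$ and
$\diam f(R)\le Cw_R$.

Fix~$R$ and a power of two~$r$, and consider the indices $j$ with $\zeta_j\in R$ and $r/2<r_j\le r$.
If there are any, then $cw_R\le r\le C\ell(\eta)w_R$ by~\eqref{EQ_zeta}, and the corresponding
points~$a_j$ lie in one disk of radius~$Cr$. The disks $D(a_j,r_j/4)$ being disjoint, there are at
most~$C$ such indices. Summation over~$r$ yields
$$
\sum_{j\colon\zeta_j\in R}r_j^t\le C\ell(\eta)^tw_R^t.
$$
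Only generations with $y\ge\eta$ contain points~$\zeta_j$, and there are at most $C\ell(\eta)$ of
them. In each one, $\sum_Rw_R^t\le Cy^{t-1}M_t(y)\le CL_t(\eta)$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{TH_charges}.}
\textit{Step 1: reduction to finitely many charges.} Sweep the part of~$\nu$ lying in $\{|w|>3\}$ onto
the circle $|w|=3$. The total mass is preserved, and in $D(0,3)$ the potential changes by a
constant. Hence \eqref{EQ_field} still holds.

The rest of the measure, obtained by removing the atoms at $a_1,\ldots,a_N$, is supported outside
the disks $D(a_j,\delta_j)$. Approximate it weakly by finitely supported measures of the same mass,
carried by its support. The integrals in~\eqref{EQ_field} converge uniformly on
$D(a_j,\delta_j/2)$. So, after halving each~$\delta_j$, we may assume that $\nu$ consists of masses
$m_i>0$ at distinct points $a_i\in\overline{D(0,3)}$, $i=1,\ldots,n$, where $n\ge N$. Below, $j$ always
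ranges over $1,\ldots,N$.

\smallskip
\textit{Step 2: the level sets.} Let
$$
u(z):=\sum_{i=1}^nm_i\log|z-a_i|-\log7,\qquad E:=\{u\le0\}.
$$
Then $u<0$ in $\overline{D(0,3)}$. By the minimum principle, every component of $\{u<0\}$ contains
some~$a_i$. Hence this set is connected, and so is its closure~$E$. By the maximum principle,
$\{u>0\}$ has no bounded components. Thus $\CE\setminus E$ is a simply connected domain.

Put $h_j(z):=u(z)-m_j\log|z-a_j|$ and $c_j:=h_j(a_j)+m_j\log(\delta_j/4)$. By~\eqref{EQ_field},
$|\nabla h_j|\le m_j/\delta_j$ in $D(a_j,\delta_j)$. On the circle $|z-a_j|=\delta_j/2$ we therefore
have
$$
0>u(z)\ge h_j(a_j)-\frac{m_j}2+m_j\log\frac{\delta_j}2>c_j.
$$
Let $U_j$ be the component of $\{u<c_j\}$ containing~$a_j$. It lies in $D(a_j,\delta_j/2)\cap E$,
contains no other charge, and is simply connected by the maximum principle. Since
$|a_j-a_l|\ge\max(\delta_j,\delta_l)$ for $l\neq j$, the domains $U_j$ are pairwise disjoint.

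\smallskip
\textit{Step 3: the motion.} For $\Re s>0$, let $F_s$ be the quasiconformal automorphism of~$\CE$
fixing $0$, $1$, $\infty$ with the Beltrami coefficient
\begin{equation}\label{EQ_mu}
\mu_s:=\frac{s-1}{s+1}\,\frac{\bar\partial u}{\partial u}.
\end{equation}
It is defined a.e., because $\partial u$ is a non-zero rational function. For every~$z$, the function
$s\mapsto F_s(z)$ is holomorphic, and $F_1$ is the identity.

Let $v$ be the multivalued harmonic conjugate of~$u$. Every branch of
$$
W:=su+iv=\frac{s+1}2\,(u+iv)+\frac{s-1}2\,(u-iv)
$$
satisfies $\bar\partial W=\mu_s\,\partial W$. Hence $W\circ F_s^{-1}$ is locally holomorphic away from
the points $F_s(a_i)$, and its real part is $(\Re s)\,u\circ F_s^{-1}$.

The period of~$W$ around $a_i$ is $2\pi\sqrt{-1}\,m_i$. So the function
$\exp(W\circ F_s^{-1}/m_i)$ is single-valued near $F_s(a_i)$, tends to zero at this point, and has
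winding number one around it. It therefore has a simple zero there. Similarly,
$\exp(W\circ F_s^{-1})$ has a simple pole at~$\infty$. It follows that
$$
(\Re s)\,u\big(F_s^{-1}(z)\big)-\sum_im_i\log|z-F_s(a_i)|
$$
extends harmonically to~$\CE$ and equals a real constant~$\kappa(s)$. Substituting $z=F_s(z_0)$,
where $z_0$ is fixed and is not a charge, we see that $\kappa$ is harmonic in~$s$.

Set $G_s:=e^{\kappa(s)}F_s$ and $a_i^s:=G_s(a_i)$. As $\sum_im_i=1$, we obtain
\begin{equation}\label{EQ_us}
u_s(z):=(\Re s)\,u\big(G_s^{-1}(z)\big)=\sum_im_i\log|z-a_i^s|.
\end{equation}
Thus $u_s$ is the Green function of the simply connected domain $\CE\setminus G_s(E)$, and
$u_s(z)=\log|z|+o(1)$ at~$\infty$. Consequently, there is $f_s\in\Sigma$ that maps $\Delta$ onto
$\C\setminus G_s(E)$ and satisfies $u_s(f_s(\zeta))=\log|\zeta|$.

The Green function of $G_s(U_j)$ with pole at~$a_j^s$ is $(c_j\Re s-u_s)/m_j$. So the conformal
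radius $r_j(s)$ of this domain at~$a_j^s$ is given by
\begin{equation}\label{EQ_radius}
m_j\log r_j(s)=c_j\Re s-\sum_{i\neq j}m_i\log|a_j^s-a_i^s|.
\end{equation}
Each term $\log|a_j^s-a_i^s|=\kappa(s)+\log|F_s(a_j)-F_s(a_i)|$ is harmonic in~$s$, since $F_s$ is
injective. Therefore $\log r_j$ is harmonic, and
$$
S(s):=\sum_{j=1}^Nr_j(s)^t
$$
is subharmonic in $\{\Re s>0\}$. Moreover, $\pi r_j(s)^2\le\area G_s(U_j)\le\area G_s(E)\le\pi$.
Hence $r_j\le1$ and $S$ is bounded. Finally, $G_1(z)=z/7$, so that $r_j(1)=\delta_j/28$.

\smallskip
\textit{Step 4: the maximum principle.} Choose $\sigma\in(0,1)$ with $\sigma|c_j|\le\eta$ for all~$j$,
and let $\Re s=\sigma$. The terms with $i\ne j$ in~\eqref{EQ_us} are subharmonic. Therefore,
by~\eqref{EQ_radius}, the mean of $u_s$ over the circle $|z-a_j^s|=e^2r_j(s)$ is at least
$$
m_j\big(2+\log r_j(s)\big)+\sum_{i\neq j}m_i\log|a_j^s-a_i^s|=2m_j+\sigma c_j\ge\eta.
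$$
So this circle contains a point where $u_s\ge\eta$. By Koebe's theorem, the disks
$D(a_j^s,r_j(s)/4)$ lie in the disjoint domains $G_s(U_j)$. Lemma~\ref{LM_sc}, applied to~$f_s$,
gives
$$
S(s)\le C\ell(\eta)^{t+1}L_t(\eta)\qquad\text{whenever $\Re s=\sigma$},
$$
with $C$ depending only on~$t$. A bounded subharmonic function in a half-plane does not exceed its
supremum over the boundary line. Hence the same bound holds for
$S(1)=28^{-t}\sum_j\delta_j^{\,t}$.\proofbox

\begin{remark}
In the coordinate $\zeta=f_1^{-1}(z/7)$ on $\{u>0\}$, the coefficient \eqref{EQ_mu} equals
$\frac{s-1}{s+1}\,\zeta/\bar\zeta$. This is the coefficient of Becker's extension for the Herglotz
function $p\equiv s$. Accordingly, $s=(1+\lambda)/(1-\lambda)$ is what the family $p_\lambda$ in the
proof of \cite[Theorem~1]{GP} becomes for $p\equiv(1+k)/(1-k)$. Formula~\eqref{EQ_mu} continues this
deformation through the critical levels of~$u$. In~\cite{GP} the motion is used to bound the
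dilatation. Here we use it at parameters where the dilatation is arbitrarily close to one.
\end{remark}

\section{The dimension spectrum of harmonic measure in arbitrary domains}\label{S_dim}
For simply connected domains the universal spectrum is described by the following result.
\begin{result}[\cite{Mak}, see also~\cite{BMS}]\label{TH_Mak}
For every $\alpha\ge1$,
$$
\Phisc(\alpha)=\inf_{0\le t\le2}\big(t+\alpha\Pi(t)\big).
$$
\end{result}
We show that connectivity plays no role in this bound.

\begin{theorem}\label{TH_dim}
Let $\omega$ be the harmonic measure of any domain in~$\CE$ with non-polar complement. Then for all
$\alpha>0$ and $0<t\le2$,
\begin{equation}\label{EQ_dim}
\dim\{z\colon\alpha_\omega(z)\le\alpha\}\le t+\alpha\Pi(t).
\end{equation}
In particular, $\Phi(\alpha)=\Phisc(\alpha)$ for all $\alpha\ge1$.
\end{theorem}

To apply Theorem~\ref{TH_charges}, we collapse pieces of the measure to points. Local modifications
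combined with gradient estimates for the Green function are also the basis of~\cite{JW}. Let
$Q_0:=[-\frac12,\frac12]^2$. For a closed dyadic subsquare $Q$ of~$Q_0$ with center~$x$ and
side~$\delta$, put
$$
B_Q:=\overline{D(x,\delta)},\qquad D_Q:=D(x,2\delta).
$$

\begin{lemma}\label{LM_count}
Let $\nu$ be a compactly supported probability measure with $V_0:=\inf_\C V^\nu>-\infty$. Let
$0<t\le2$, $0<\eta\le1$ and $\Lambda\ge\ell(\delta)$. Consider the dyadic squares $Q\subset Q_0$ of
side~$\delta$ with the following properties:
\begin{itemize}
\item[(i)] $\nu(D_Q)\ge\eta$;
\item[(ii)] $V^\nu\le V_0+\eta$ quasi-everywhere on some compact set $K_Q\subset B_Q$ with
$\capa K_Q\ge\delta e^{-\Lambda}$.
\end{itemize}
Their number does not exceed $C\delta^{-t}\Lambda^t\ell(\eta)^{t+2}L_t(\eta)$.
\end{lemma}
\begin{proof}
Split the squares into at most $C\ell(\eta)$ classes so that, within a class, the centers are at
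distance at least $10\delta$ from each other and $m\le\nu(D_Q)<2m$ for a common $m\ge\eta$. Let
$Q_1,\ldots,Q_N$ be one class. Denote the centers by~$x_j$, and put $D_j:=D_{Q_j}$ and
$m_j:=\nu(D_j)$. The function
$$
h_j(z):=\int_{\C\setminus D_j}\log|z-w|\,\di\nu(w)+m_j\log(4\delta)-V_0
$$
is harmonic in~$D_j$, and $h_j\ge V^\nu-V_0\ge0$ there. Let $\tau$ be the equilibrium measure of
$K_{Q_j}$. By (ii), \eqref{EQ_Frostman} and Fubini's theorem,
\begin{align*}
\int h_j\,\di\tau&=\int(V^\nu-V_0)\,\di\tau+\int_{D_j}\big(\log(4\delta)-V^\tau\big)\,\di\nu\\
&\le\eta+m_j\log\frac{4\delta}{\capa K_{Q_j}}\le C\Lambda m_j.
\end{align*}
Harnack's inequality now gives $h_j(x_j)\le C\Lambda m_j$, and hence
\begin{equation}\label{EQ_grad}
\bigg|\int_{\C\setminus D_j}\frac{\di\nu(w)}{z-w}\bigg|=|\nabla h_j(z)|\le\frac{C\Lambda m_j}\delta
\qquad\text{for $z\in D(x_j,\delta)$}.
\end{equation}

Form a new probability measure $\nu^*$ by moving, for every~$l$, all the mass of~$D_l$ to~$x_l$. For
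$z\in D(x_j,\delta)$, this changes the integral in~\eqref{EQ_grad} by at most
$$
\sum_{l\ne j}\int_{D_l}\Big|\frac1{z-x_l}-\frac1{z-w}\Big|\,\di\nu(w)
\le\sum_{l\ne j}\frac{Cm\delta}{|x_l-x_j|^2}\le\frac{Cm\,\ell(\delta)}\delta,
$$
because the centers are $\delta$-separated points of~$Q_0$. Thus $\nu^*$ satisfies the hypotheses of
Theorem~\ref{TH_charges} with $a_j=x_j$ and $\delta_j=\delta/(C_1\Lambda)$, where $C_1\ge1$ is an
absolute constant. Therefore $N\delta^t\le C\Lambda^t\ell(\eta)^{t+1}L_t(\eta)$. It remains to add up
over the classes.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{TH_dim}.} After a M\"obius transformation, the base point
is~$\infty$ and the complement $K$ of the domain lies in~$Q_0$. Then $\omega$ is the equilibrium
measure of~$K$. By~\eqref{EQ_Frostman}, $V^\omega$ attains its infimum quasi-everywhere on~$K$.

Let $X\subset K$ be the set in~\eqref{EQ_dim}. Fix $\alpha'>\alpha$, $q>\Pi(t)$ and
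$\gamma>t+\alpha'q$. Call a dyadic square $Q\subset Q_0$ of side~$\delta$ \textsl{heavy} if
$\omega(D_Q)\ge\delta^{\alpha'}$, and let $X_\delta$ be the union of the sets $K\cap Q$ over all heavy
squares of side~$\delta$. If $z\in X$, then $\omega(D(z,\delta))\ge\delta^{\alpha'}$ for infinitely
many $\delta=2^{-k}$. Hence $z$ belongs to infinitely many of the sets~$X_\delta$.

Consider first the heavy squares with $\capa(K\cap B_Q)\ge\delta^{1+3/\gamma}$. Lemma~\ref{LM_count}
applies to them with $\eta=\delta^{\alpha'}$ and $\Lambda=(1+3/\gamma)\ell(\delta)$. In view
of~\eqref{EQ_L}, their number is at most $C\delta^{-t-\alpha'q}\ell(\delta)^{2t+2}$.

There are at most $\delta^{-2}$ other heavy squares. For each of them, \eqref{EQ_content} gives
$\mathcal H^\gamma_\infty(K\cap Q)\le C\delta^3$. Altogether,
$$
\mathcal H^\gamma_\infty(X_\delta)\le C\delta^{\gamma-t-\alpha'q}\ell(\delta)^{2t+2}+C\delta.
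$$
The right-hand side is summable over $\delta=2^{-k}$. Therefore $\mathcal H^\gamma_\infty(X)=0$, and so
$\dim X\le\gamma$. This proves~\eqref{EQ_dim}.

Since $B(t)\to0$ as $t\to0$, the estimate extends to $t=0$. For $\alpha\ge1$, Theorem~\ref{TH_Mak} then
gives $\Phi(\alpha)\le\Phisc(\alpha)$. The opposite inequality is trivial.\proofbox

\begin{corollary}\label{CR}
There is an absolute constant $c>0$ such that for all $\alpha>1$,
$$
\Phi(\alpha)\le\alpha-c\,\frac{(\alpha-1)^2}\alpha\qquad\text{and}\qquad
\Phi(\alpha)\le2-\frac c\alpha.
$$
\end{corollary}
\begin{proof}
There is $C\ge1$ such that $B(t)\le Ct^2$ and $\Pi(t)\le C(2-t)^2$ for $0\le t\le2$; see
\cite[Chapter~8]{PomBB} for the first estimate and~\cite{JM} for the second. Apply~\eqref{EQ_dim} with
$t=(\alpha-1)/(2C\alpha)$ and with $t=2-1/(2C\alpha)$.
\end{proof}

\section{Littlewood's problem on the spherical derivative}\label{S_Lit}
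For $0<t<2$, let
$$
A_t(n):=\sup_{\deg P\le n}\ \int_\UD\Big(\frac{|P'|}{1+|P|^2}\Big)^{2-t}\,\di A,
$$
where $P$ is a polynomial. Littlewood's problem concerns $t=1$.

\begin{theorem}\label{TH_Lit}
For each $t\in(0,2)$ there is $C$ such that for all $n\ge4$,
\begin{equation}\label{EQ_Lit}
\frac{L_t(1/n)}{C(\log n)^C}\le A_t(n)\le C(\log n)^C\,L_t(1/n).
\end{equation}
In particular, $\limsup_{n\to\infty}\log A_t(n)/\log n=\Pi(t)$, and Littlewood's exponent
equals~$B(1)$.
\end{theorem}

\begin{proof}
Put $p:=2-t$. The last assertion follows from \eqref{EQ_Lit} and~\eqref{EQ_L}.

\smallskip
\textit{The upper bound.} Let $K:=\{|P|\le1\}$. It is enough to prove the required bound for
$$
J(P):=\int_{Q_0\cap K}|P'|^p\,\di A .
$$
Indeed, splitting $Q_0$ according to the size of~$|P|$, we get
$$
\int_{Q_0}\Big(\frac{|P'|}{1+|P|^2}\Big)^p\,\di A\le C\sum_{k\ge0}2^{-kp}J(2^{-k}P),
$$
and the substitution $z\mapsto2z$ takes us from $D(0,\frac12)\subset Q_0$ to~$\UD$. As the bound
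increases with~$n$, we may assume that $\deg P=n\ge1$, writing $\ell(1/n)$ in place of~$\log n$.

The measure $\di\mu:=\pi^{-1}|P'|^2\mathbf 1_K\,\di A$ has mass~$n$. Let $\nu:=\mu/n$. Changing
variables, we find
$$
nV^\nu(z)+\mathrm{const}=\frac1\pi\int_\UD\log|P(z)-\xi|\,\di A(\xi)=
\begin{cases}\frac12(|P(z)|^2-1),&z\in K,\\ \log|P(z)|,&z\notin K.\end{cases}
$$
Hence $V^\nu\le\inf V^\nu+1/n$ on~$K$. By H\"older's inequality, for every square~$Q$,
\begin{equation}\label{EQ_Holder}
\int_{Q\cap K}|P'|^p\,\di A\le C\mu(Q)^{p/2}\big(\area(Q\cap K)\big)^{t/2}.
\end{equation}

Now call a dyadic square \textsl{heavy} if $\mu(Q)>1$. Let $\delta_*$ be the largest power of two not
exceeding $n^{-1/t}$. Partition $Q_0$ into heavy squares of side~$\delta_*$ and maximal non-heavy
squares of side at least~$\delta_*$. By~\eqref{EQ_Holder}, the former contribute to $J(P)$ at most
$C\delta_*^{\,t}\sum\mu(Q)\le C$. If $Q_0$ itself is not heavy, then $J(P)\le C$. Otherwise each of the
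latter squares is a child of a heavy square~$Q$ of side $\delta>\delta_*$. The non-heavy children
of~$Q$ contribute at most $C(\area(Q\cap K))^{t/2}$.

If $\capa(K\cap B_Q)<\delta^{1+3/t}$, this is at most $C\delta^3$ by~\eqref{EQ_content}. The sum over
all such squares of all sizes is bounded. The remaining heavy squares satisfy the hypotheses of
Lemma~\ref{LM_count} with $\eta=1/n$ and $\Lambda=(3/t)\ell(\delta)\le C\ell(1/n)$, and each of them
contributes at most $C\delta^t$. There are at most $C\ell(1/n)$ values of~$\delta$. Therefore
$J(P)\le C\ell(1/n)^{2t+3}L_t(1/n)$.

\smallskip
\textit{The lower bound.} Let $f\in\Sigma$ with $b_0=0$, let $4\le k\le n$, and let $P_k$ be the $k$-th
Faber polynomial of~$f$. By the Grunsky inequality \cite[Chapter~3]{Pom},
$$
P_k(f(\zeta))=\zeta^k+T(\zeta),\qquad T(\zeta)=\sum_{l\ge1}\beta_l\zeta^{-l},\qquad
\sum_{l\ge1}l|\beta_l|^2\le k.
$$
For $|\zeta|\ge e^{1/k}$, the Cauchy\,--\,Schwarz inequality gives $|T|\le k$ and $|T'|\le k^{3/2}/2$.

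Put $P:=P_k/k$ and $R:=\{\zeta\colon k<|\zeta|^k<ek\}$. On~$R$ we have $|\zeta|<2$, $|f|<4$,
$|P\circ f|\le e+1$ and $|(P\circ f)'|\ge k/4$. Consider the polynomial $z\mapsto P(4z)$ and change
variables. With $y_k:=\log(ek)/k$, we obtain
$$
A_t(n)\ge c\int_R\frac{|(P\circ f)'|^p\,|f'|^t}{(1+|P\circ f|^2)^p}\,\di A
\ge ck^{1-t}\int_0^{2\pi}|f'(e^{y_k+i\theta})|^t\,\di\theta .
$$
By the second inequality in~\eqref{EQ_Koebe}, $M_t(1/k)\le C(\log k)^{4t}M_t(y_k)$. Hence
$$
k^{1-t}M_t(1/k)\le C(\log n)^{4t}A_t(n).
$$
Given $y\in[1/n,1]$, take $k:=\max(4,\lceil1/y\rceil)$. Then
$y^{t-1}M_t(y)\le Ck^{1-t}M_t(1/k)$, and the lower bound follows.
\end{proof}

\section{Examples and remarks}\label{S_ex}
The value of $B(t)$ is unknown for $0<t<2$, and we do not determine it. Our theorems show that the
problems considered above are equivalent to finding it. For instance, the estimates
$0.23<B(1)\le0.46$ of \cite{BS2} and~\cite{HS} now apply to Littlewood's exponent without any
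unpublished input.

The proof of Theorem~\ref{TH_dim} treats squares of very small capacity separately. This cannot be
avoided.

\begin{example}\label{EX}
Let $P$ have simple zeros at the centers of the $\delta^{-2}$ dyadic squares of side~$\delta$
in~$Q_0$, and no other zeros. For small $\varepsilon$, the set $K:=\{|P|\le\varepsilon\}$ has exactly
one component in each square, and each component has harmonic measure~$\delta^2$. So all the squares
satisfy condition~(i) of Lemma~\ref{LM_count} with $\nu=\omega$ and $\eta=\delta^2$.

Suppose that the conclusion of the lemma held with $\Lambda=\ell(\delta)$ without the capacity
assumption. Taking $t=1$, we would get $\delta^{-2}\le C\delta^{-1-2q}$ for every $q>B(1)$. This is
false, because $B(1)<1/2$. Thus the simply connected bound for the \textit{number} of disks of given
harmonic measure does not hold uniformly over all domains, although the bound for the Hausdorff
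dimension does.
\end{example}

\begin{remark}
Suppose that $K\subset Q_0$ is uniformly perfect, i.e.
$\capa\big(K\cap\overline{D(z,r)}\big)\ge cr$ for $z\in K$ and $0<r\le1$, with $c$ depending on~$K$.
Then every square meeting~$K$ satisfies condition~(ii) with $\nu=\omega$ and
$\Lambda=\ell(\delta)+C$, where $C$ depends on~$K$. In this case Lemma~\ref{LM_count} gives the
counting bound as well.
\end{remark}

\begin{remark}
Some restriction on~$\alpha$ is needed for the equality $\Phi=\Phisc$. By Beurling's estimate,
$\alpha_\omega\ge1/2$ everywhere for simply connected domains, whereas this fails for complements of
thin Cantor sets; see~\cite{GM}.
\end{remark}

\begin{remark}
Corollary~\ref{CR} is a quantitative form of the Jones\,--\,Wolff theorem, which was not used in its
proof. Indeed, let $\alpha>1$ and $0<\varepsilon<c(\alpha-1)^2/\alpha$. If the set
$\{\alpha-\varepsilon<\alpha_\omega<\alpha\}$ had positive harmonic measure, then by the mass
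distribution principle its dimension would be at least $\alpha-\varepsilon>\Phi(\alpha)$. Countably
many such intervals cover $(1,+\infty)$, and $\alpha_\omega$ is finite $\omega$-a.e. Hence $\omega$ is
carried by $\{\alpha_\omega\le1\}$, a set of dimension at most one.
\end{remark}

\section{A question concerning uniform bounds for integral means}\label{S_unif}
It remains to justify~\eqref{EQ_L}. The point is that $B(t)$ is defined by the growth of individual
functions, while we need a bound for the whole class~$\Sigma$. This fact is familiar from the theory
of fractal approximation~\cite{CJ,Mak}, and we claim no novelty for it. For completeness, here is a
short proof.

\begin{theorem}\label{TH_unif}
Let $0<t\le2$ and $b>B(t)$. Then $M_t(y)\le Cy^{-b}$ for $0<y\le1$. Moreover, \eqref{EQ_L} holds.
\end{theorem}
\begin{proof}
For $M\ge1$, let $\clS(M)$ be the compact class of univalent functions $h$ in~$\UD$ with $h(0)=0$,
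$h'(0)=1$ and $|h|\le M$. The functional
$$
I(h):=\int_\UD|h'(z)|^t(1-|z|)^{b-1}\,\di A(z)
$$
is finite and lower semicontinuous on~$\clS(M)$. By Baire's theorem, it is bounded on a non-empty
relatively open set $\mathcal U\subset\clS(2)$. Choose $h_0\in\mathcal U$ and $0<\rho<\rho'<1$ such
that $h_0(\rho z)/\rho$ belongs to~$\mathcal U$. By the Schwarz lemma, there is $\vartheta<1$ with
$|h_0(w)|\le2\vartheta|w|$ for $|w|\le\rho'$.

Fix~$M$. For $g\in\clS(M)$, the root transform $g_n(z):=z\big(g(z^n)/z^n\big)^{1/n}$ is univalent
and satisfies
$$
|g_n|\le M^{1/n},\qquad|g_n'(z)|\ge|g'(z^n)|/M.
$$
As $n\to\infty$, it tends to the identity on compact sets, uniformly in~$g$. So we can fix~$n$ such
that $\rho M^{1/n}\le\rho'$, $\vartheta M^{1/n}\le1$, and $h:=h_0(\rho g_n)/\rho\in\mathcal U$ for all
$g\in\clS(M)$. Then $|h'(z)|\ge c|g'(z^n)|$ with $c$ independent of~$g$. The substitution $w=z^n$ shows
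that $I$ is bounded on~$\clS(M)$.

Let $\psi$ map $\UD$ conformally onto $\{1<|\zeta|<4,\ |\arg\zeta|<3\pi/4\}$ with $\psi(0)=2$. For
$f\in\Sigma$, the function $(f\circ\psi-f(2))/(f\circ\psi)'(0)$ belongs to $\clS(M)$ for an absolute
constant~$M$. On the set $\{1<|\zeta|<3,\ |\arg\zeta|\le\pi/2\}$, the reflection principle shows that
$|(\psi^{-1})'|$ is comparable to~$1$ and $1-|\psi^{-1}(\zeta)|$ is comparable to $|\zeta|-1$. Applying
this to $f(\zeta)$ and to $-f(-\zeta)$, we get
$$
\int_{1<|\zeta|<3}|f'(\zeta)|^t(|\zeta|-1)^{b-1}\,\di A(\zeta)\le C\qquad\text{for all $f\in\Sigma$}.
$$
By monotonicity of the integral means, $M_t(y)\le Cy^{-b}$. Since $b+1-t>\Pi(t)\ge0$, it follows
that $L_t(\eta)\le C\eta^{-(b+1-t)}$. Thus the upper limit in~\eqref{EQ_L} is at most~$\Pi(t)$.

Conversely, if $h\in\clS(M)$, then $f(\zeta):=1/h(1/\zeta)$ belongs to~$\Sigma$, and
$|f'(\zeta)|\ge M^{-2}|h'(1/\zeta)|$. As $L_t(\eta)\ge\eta^{t-1}M_t(\eta)$, the upper limit is at
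least~$\Pi(t)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AIM} K.~Astala, T.~Iwaniec and G.~Martin, \textit{Elliptic partial differential equations
and quasiconformal mappings in the plane}, Princeton Univ. Press, 2009.

\bibitem{Be} J.~Becker, \textit{L\"ownersche Differentialgleichung und quasikonform fortsetzbare
schlichte Funktionen}, J. Reine Angew. Math. \textbf{255} (1972), 23--43.

\bibitem{BS} D.~Beliaev and S.~Smirnov, \textit{On Littlewood's constants}, Bull. London Math. Soc.
\textbf{37} (2005), 719--726.

\bibitem{BS2} D.~Beliaev and S.~Smirnov, \textit{Random conformal snowflakes}, Ann. of Math. (2)
\textbf{172} (2010), 597--615.

\bibitem{BMS} I.~Binder, N.~Makarov and S.~Smirnov, \textit{Harmonic measure and polynomial Julia
sets}, Duke Math. J. \textbf{117} (2003), 343--365.

\bibitem{BH} B.~Branner and J.\,H.~Hubbard, \textit{The iteration of cubic polynomials.~I}, Acta Math.
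\textbf{160} (1988), 143--206.

\bibitem{CJ} L.~Carleson and P.\,W.~Jones, \textit{On coefficient problems for univalent functions and
conformal dimension}, Duke Math. J. \textbf{66} (1992), 169--206.

\bibitem{Er} A.\,E.~Eremenko, \textit{Lower estimate in Littlewood's conjecture on the mean spherical
derivative of a polynomial and iteration theory}, Proc. Amer. Math. Soc. \textbf{112} (1991),
713--715.

\bibitem{GM} J.\,B.~Garnett and D.\,E.~Marshall, \textit{Harmonic measure}, Cambridge Univ. Press, 2005.

\bibitem{GP} P.~Gumenyuk and I.~Prause, \textit{Quasiconformal extensions, Loewner chains, and the
$\lambda$-Lemma}, Anal. Math. Phys. \textbf{8} (2018), 621--635.

\bibitem{HS} H.~Hedenmalm and S.~Shimorin, \textit{Weighted Bergman spaces and the integral means
spectrum of conformal mappings}, Duke Math. J. \textbf{127} (2005), 341--393.

\bibitem{JM} P.\,W.~Jones and N.\,G.~Makarov, \textit{Density properties of harmonic measure}, Ann. of
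Math. (2) \textbf{142} (1995), 427--455.

\bibitem{JW} P.\,W.~Jones and T.\,H.~Wolff, \textit{Hausdorff dimension of harmonic measures in the
plane}, Acta Math. \textbf{161} (1988), 131--144.

\bibitem{LW} J.\,L.~Lewis and J.-M.~Wu, \textit{On conjectures of Arakelyan and Littlewood},
J. Analyse Math. \textbf{50} (1988), 259--283.

\bibitem{Lit} J.\,E.~Littlewood, \textit{On some conjectural inequalities, with applications to the
theory of integral functions}, J. London Math. Soc. \textbf{27} (1952), 387--393.

\bibitem{Mak} N.\,G.~Makarov, \textit{Fine structure of harmonic measure}, St. Petersburg Math. J.
\textbf{10} (1999), 217--268.

\bibitem{Pom} Ch.~Pommerenke, \textit{Univalent functions}, Vandenhoeck \& Ruprecht, 1975.

\bibitem{PomBB} Ch.~Pommerenke, \textit{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem{Ran} T.~Ransford, \textit{Potential theory in the complex plane}, Cambridge Univ. Press, 1995.
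\end{thebibliography}

\end{document}
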